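\documentclass[12pt,a4paper]{article}
\usepackage{a4,times}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\osc}{\mathop{\rm osc}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\WW}{\mathrm{W}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\BV}{\mathrm{BV}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{ttt}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[lem]{Definition}

\title{ON SECOND DERIVATIVES AND LEVEL SETS OF SOLUTIONS TO THE
INFINITY POISSON EQUATION IN THE PLANE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every viscosity solution of $\Delta_\infty u=f$ on a plane
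domain belongs to $\WW^{2,q}_\loc$ for all $q<3/2$, provided that
$f\in\CC^{1,1}_\loc$. The function $f$ may vanish and may change sign. The
result is optimal in two respects: it fails for $q=3/2$ when $f$ is constant,
and the gradient of $u$ need not have bounded variation when $f$ is only
$\CC^{1,\alpha}$ for all $\alpha<1$. As a consequence, solutions have the
Morse--Sard property and almost all their level sets are locally finite unions
of $\CC^1$--curves of finite turn.

\medskip
\noindent
{\bf Key words:} {\it infinity Poisson equation, viscosity solutions,
$\WW^{2,q}$--estimates, Morse--Sard property, level sets.}
\end{abstract}

\section*{Introduction}

Let $\Omega$ be an open subset of $\R^2$. The infinity Poisson equation
\begin{equation}
\label{eq}
\Delta_\infty u:=\sum_{i,j=1}^2 D_iu\,D_ju\,D_{ij}u=f\quad\mbox{in }\Omega
\end{equation}
prescribes the second derivative of $u$ in one direction only, that of the
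gradient. Its solutions are understood in the viscosity sense, and it is a basic
question whether they have second derivatives in the sense of Sobolev. The
solution $|x_1|^{4/3}$, for which $f$ is constant, and Aronsson's solution
$|x_1|^{4/3}-|x_2|^{4/3}$ \cite{Ar}, for which $f=0$, show that one can expect
at most $\CC^{1,1/3}$ and $\WW^{2,q}_\loc$ with $q<3/2$. For $f=0$ this
regularity has been conjectured (see, for example, \cite{PMZ}).

The H\"older regularity of the gradient has been studied mostly for $f=0$. In
the plane, Savin \cite{Sa} proved that solutions are $\CC^1$, and Evans and
Savin \cite{ESa} that they are $\CC^{1,\alpha}$. Recently Xu \cite{Xu} reached
the exponent $1/3$ and showed that critical points are isolated. In higher
dimensions Evans and Smart \cite{ESm} proved differentiability everywhere, and
a $\CC^{1,\alpha}$--estimate is given in the preprint \cite{OA}.

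For $f\ne0$ the picture changes. The critical set may contain curves. Lu and
Wang \cite{LW} proved that the Dirichlet problem is uniquely solvable when
$f>0$ or $f<0$, but uniqueness fails when $f$ changes sign. Lindgren \cite{Li}
proved that solutions are everywhere differentiable if $f\in\CC^1$. For constant
$f$ and zero boundary values on a convex domain satisfying an interior sphere
condition, Crasta and Fragal\`a \cite{CF} obtained semiconcavity and
$\CC^1$--smoothness.

The work closest to ours is due to Koch, Zhang and Zhou. They proved that
$|Du|^\alpha\in\WW^{1,2}_\loc$ for all $\alpha>0$ if $f=0$ \cite{KZZ1}, and for
all $\alpha>3/2$ if $f$ is continuous, has bounded variation and does not vanish
\cite{KZZ2}. These estimates concern the vector $D^2u\,Du$. They give no
information on the remaining entry of the Hessian, which is $|Du|$ times the
curvature of the level curves.

In this paper we estimate the whole Hessian, for right-hand sides of arbitrary
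sign. Our main result (Theorem~\ref{main}) states that every solution
of~(\ref{eq}) in the disc $B_2$ satisfies
\begin{equation}
\label{est}
\|D^2u\|_{\LL^q(B_1)}\le
C_q\Bigl(\|u\|_{\LL^\infty(B_2)}+\|f\|_{\CC^{1,1}(B_2)}^{1/3}\Bigr),
\qquad 1<q<\tfrac32 .
\end{equation}
Nothing is assumed about the zeros of $f$, the critical points of $u$, or
uniqueness; in particular the case $f=0$ is included. We also show
(Theorem~\ref{sharp}) that $\CC^{1,1}$ is the exact threshold on the H\"older
scale: for a certain $f\in\bigcap_{\alpha<1}\CC^{1,\alpha}$ the Hessian of a
solution is not even a measure. The threshold is already visible for functions
of one variable. There $u'$ is the cube root of a primitive of $3f$, and the
regularity of $u'$ is given by the theorem of Ghisi and Gobbino \cite{GG} on
roots of smooth functions.

The proof has three parts. Where $u$ is close to a nonconstant linear function,
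we estimate the curvature of the level curves by an integral identity that is
coercive precisely for $q<3/2$. Next we show that $D|Du|\in\LL^q$ up to the
critical set, using a weight adapted to the zero set of $f$. Then a covering
argument bounds the full Hessian by $D|Du|$. The upper gradient bound in the
first part is a Bernstein argument in the style of \cite{ESm}, and our use of
the Jacobian of $Du$ for energy estimates follows \cite{KZZ1,KZZ2}.

Finally, we combine (\ref{est}) with the theorems of Bourgain, Korobkov and
Kristensen \cite{BKK} to describe the critical values and almost all level sets
of solutions (Corollary~\ref{levels}).

\section{Preliminaries}

We write $B(x,r)$ for an open disc, $B_r=B(0,r)$, and $|E|$ for the Lebesgue
measure of $E$. The norm in $\CC^{1,1}$ is
$\|f\|_{\LL^\infty}+\|Df\|_{\LL^\infty}+\|D^2f\|_{\LL^\infty}$. An exponent
$q\in(1,3/2)$ is fixed throughout. The letters $C$ and $c$ denote positive
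constants that depend at most on $q$, unless we say otherwise.

By {\it a solution} of (\ref{eq}) we mean a continuous function $u$ with the
following property: if $\varphi\in\CC^2$ and $u-\varphi$ has a local maximum
(minimum) at $x$, then $\Delta_\infty\varphi(x)\ge f(x)$ (respectively,
$\le f(x)$). This notion is stable under locally uniform convergence of $u$ and
$f$. If $u$ is a solution and $r,\lambda>0$, then
\begin{equation}
\label{scal}
\frac{u(x_0+rx)-u(x_0)}{r\lambda}\quad
\mbox{is a solution with right-hand side}\quad \frac{r}{\lambda^3}f(x_0+rx).
\end{equation}

Let $v$ be a smooth function. On the set where $Dv\ne0$ we put
$$
s=|Dv|=e^w,\qquad p=s^3,\qquad n=\frac{Dv}{s},\qquad \tau=n^\perp,
$$
where $\perp$ is the rotation by $\pi/2$, and
$$
N=n\cdot D,\qquad T=\tau\cdot D,\qquad
a=\frac{D^2v(n,\tau)}{s},\qquad \kappa=\frac{D^2v(\tau,\tau)}{s}.
$$
Thus $a$ is the curvature of the gradient lines and $\kappa$ that of the level
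curves. Direct differentiation gives
\begin{equation}
\label{fr1}
\begin{gathered}
Nn=a\tau,\qquad Tn=\kappa\tau,\qquad N\tau=-an,\qquad T\tau=-\kappa n,\\
\dv n=\kappa,\qquad \dv\tau=-a,\qquad Tw=a,\qquad Nw=s^{-3}\Delta_\infty v .
\end{gathered}
\end{equation}
Hence $NT-TN=-aN-\kappa T$, and for any smooth $\varphi$
\begin{equation}
\label{fr2}
N^2\varphi=D^2\varphi(n,n)+aT\varphi,\qquad
T^2\varphi=D^2\varphi(\tau,\tau)-\kappa N\varphi .
\end{equation}
If $\theta$ is a local branch of the argument of $n$, then
$(D\theta)^\perp=a\tau-\kappa n$. Therefore
\begin{equation}
\label{fr3}
\dv(a\tau-\kappa n)=0,\qquad\mbox{that is,}\qquad Ta=N\kappa+\kappa^2+a^2 .
\end{equation}
For $\varphi$ with compact support in $\{Dv\ne0\}$ we have
\begin{equation}
\label{ibp}
\int\kappa\varphi=-\int N\varphi .
\end{equation}
We use the same notation for a function of class $\WW^{2,1}$ whose gradient is
locally bounded away from $0$ and $\infty$. Then (\ref{fr1}) holds almost
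everywhere, and (\ref{ibp}) holds for bounded $\varphi\in\WW^{1,1}$ with compact
support.

\section{On solutions that are close to a linear function}

This section is devoted to the following local result.

\begin{ttt}
\label{flat}
{\sl There is an absolute constant $\delta_0>0$ with the following property. Let
$0<\delta\le\delta_0$, $|P|\le1$, and let $u\in\CC(\overline B_5)$ be a solution
in $B_5$ such that
$$
|u(x)-P\cdot x|\le\delta\ \mbox{ in }B_5,\qquad \|f\|_{\CC^{1,1}(B_5)}\le\delta .
$$
Then

(i) $u$ is Lipschitz in $B_3$, and $|Du|\le\max\{|P|,\frac14\}+C\delta^{1/2}$
there.

\noindent If $|P|=1$, then in addition

(ii) $\bigl||Du|-1\bigr|\le C\delta^{1/8}$ almost everywhere in $B_{1/2}$;

(iii) $u\in\WW^{2,q}(B_{1/2})$ and $\|D^2u\|_{\LL^q(B_{1/2})}\le C$;

(iv) $s\in\WW^{1,2}(B_{1/2})$ and $Np=3f$;

(v) if $G(p,x)$ is of class $\CC^1$, $G_p\ge0$, and $G$ vanishes for $x$ outside
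a compact subset of $B_{1/2}$, then
\begin{equation}
\label{jac}
\int\Bigl(3pG_pa^2+a\,\tau\cdot G_x-\kappa\,(3fG_p+n\cdot G_x)\Bigr)\le0 .
\end{equation}
Here the derivatives of $G$ are evaluated at $(p(x),x)$.}
\end{ttt}

We obtain it from estimates for smooth functions.

\begin{df}
\label{dapp}
Let $0<\delta\le1/2$. A function $v\in\CC^\infty(B_4)$ is {\it a
$\delta$--approximate solution} if there are $\ve\in(0,\delta]$ and
$F\in\CC^\infty(B_4)$ such that
\begin{equation}
\label{app}
Nw+\ve\kappa=g:=Fe^{-3w}\quad\mbox{on the set }\{s>1/4\},
\end{equation}
and, everywhere in $B_4$,
\begin{equation}
\label{appF}
|F|\le2\delta,\qquad |DF|\le2\delta(1+|Dv|),\qquad |D^2F|\le2\delta(1+|D^2v|).
\end{equation}
\end{df}

Since solutions of (\ref{eq}) are not determined by their boundary values, we
add a small term of order zero to the approximating equation. It selects the
given solution.

\begin{lem}
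\label{lapp}
{\sl Under the assumptions of Theorem~\ref{flat} there are $\delta$--approximate
solutions $v_k$ such that $\ve_k\to0$, and $v_k\to u$, $F_k\to f$ uniformly in
$B_4$.}
\end{lem}

\begin{proof}
Fix $0<\sigma\le1/6$. Choose a smooth $\tilde u$ with $|\tilde u-u|\le\sigma$ on
$\overline B_4$, and then $\lambda\in(0,\delta]$ with
$\lambda\|\tilde u\|_{\CC^{1,1}(B_4)}\le\delta$. Let $\tilde f$ be a
mollification of $f$ with $|\tilde f-f|\le\lambda\sigma$ on $\overline B_4$.
Take an even function $\chi\in\CC_0^\infty(B_{1/4})$ with $\chi\ge0$,
$\chi(0)>0$, and put $E(\xi)=|\xi|^2I-\xi\otimes\xi+\chi(\xi)I\ge0$. For
$0<\ve\le\delta$ consider the problem
$$
\Delta_\infty v+\ve E(Dv):D^2v=F:=\tilde f+\lambda(v-\tilde u)\ \mbox{ in }B_4,
\qquad v=u\ \mbox{ on }\partial B_4 .
$$
The coefficients are smooth. The eigenvalues of the coefficient matrix are
bounded away from zero and their ratio is at most $1/\ve$. Moreover $F$ does not
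depend on $Dv$ and increases with $v$. So there is a solution
$v\in\CC^2(B_4)\cap\CC(\overline B_4)$ by \cite[Theorem~12.5]{GT}, and it is
smooth in $B_4$ by Schauder's theory. It satisfies (\ref{app}).

We claim that $|u-v|\le5\sigma$ if $\ve$ is small enough. Let $(x,y)$ maximize
$u(y)-v(x)-|x-y|^2/(2t)$ on $\overline B_4\times\overline B_5$. Then
$|x-y|^2\le2t\osc u$. So we can fix $t>0$, independently of $\ve$, such that
$|x-y|<1$, $|u(x)-u(y)|\le\sigma$ and $|f(x)-f(y)|\le\lambda\sigma$. If
$x\in\partial B_4$, the maximum is at most $\sigma$. Otherwise
$z\mapsto u(z)-v(z+x-y)$ has a local maximum at $y$, whence
$\Delta_\infty v(x)\ge f(y)$. Also $Dv(x)=(y-x)/t$ and $D^2v(x)\ge-I/t$, so
$\ve E(Dv):D^2v\ge-\lambda\sigma$ at $x$ for small $\ve$. The equation now gives
$v(x)-\tilde u(x)\ge-3\sigma$, and the maximum is at most $5\sigma$. Thus
$u-v\le5\sigma$. Changing all signs we get the claim.

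The bounds (\ref{appF}) follow from the choice of $\lambda$, and
$|F-f|\le7\lambda\sigma$. It remains to let $\sigma\to0$.
\end{proof}

In the next four lemmas $v$ is a $\delta$--approximate solution, $|P|\le1$,
$|v-P\cdot x|\le2\delta$ in $B_4$, and $\delta$ is smaller than a suitable
absolute constant. We put $J=a^2+\ve\kappa^2$. On $\{s>1/4\}$ we have
\begin{equation}
\label{gb}
|g|\le C\delta,\qquad |Ng|\le C\delta(1+|Nw|),\qquad |Dw|^2\le J+C\delta^2 .
\end{equation}

\begin{lem}
\label{lup}
{\sl Let $m=\max\{|P|,1/4\}$. Then $s\le m+C\delta^{1/2}$ in $B_3$.}
\end{lem}

\begin{proof}
Let $h=v-P\cdot x$, and let $\eta\in\CC_0^\infty(B_4)$, $0\le\eta\le1$, $\eta=1$
on $B_3$. Consider a point where $s\eta^2e^{h^2/(2\delta)}$ attains a positive
maximum. Since $1\le e^{h^2/(2\delta)}\le e^{2\delta}$, it suffices to show that
$s\eta\le m+C\delta^{1/2}$ at this point. We may assume that $s>m$ there.

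Put $b=2\log\eta+h^2/(2\delta)$ and $\Lambda=s+1/\eta$. At our point $w+b$ has a
local maximum. Hence $|Dw|=|Db|\le C\Lambda$, so that
$|a|+\ve|\kappa|\le C\Lambda$, and
$$
(N^2+\ve T^2)(w+b)\le0 .
$$
By (\ref{app}) and (\ref{fr3}),
$$
(N^2+\ve T^2)w=Ng-\ve N\kappa+\ve Ta=Ng+\ve(\kappa^2+a^2)\ge-C\Lambda .
$$
Let $\A=n\otimes n+\ve\,\tau\otimes\tau$. Then $\A:D^2h=F/s^2$ is bounded, and
$\A(Dh,Dh)\ge(Nh)^2\ge(s-m)^2$. By (\ref{fr2}),
$$
(N^2+\ve T^2)b=\A:D^2b+aTb-\ve\kappa Nb\ge\delta^{-1}(s-m)^2-C\Lambda^2 .
$$
Consequently $s-m\le C\delta^{1/2}(s+1/\eta)$, which gives the required bound
for small $\delta$.
\end{proof}

From now on $|P|=1$. In particular $s\le2$ in $B_3$.

\begin{lem}
\label{len}
{\sl We have $\int_{B_3}|Dv-P|^2\le C\delta^{1/2}$ and
$\int_{B_2}(s-\frac14)_+^2\,J\le C\delta^{1/4}$.}
\end{lem}

\begin{proof}
Write $|Dv-P|^2=s^2-1-2P\cdot(Dv-P)$. The first estimate follows from
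Lemma~\ref{lup} and the divergence theorem.

Regard $K=(s-\frac14)_+^3$ as a function of $w$, so that
$K'=3s(s-\frac14)_+^2$ and $K+K'+|K''|\le C\sqrt{K'}$ in $B_3$. Let
$\zeta\in\CC_0^\infty(B_3)$. Testing (\ref{fr3}) with $K\zeta$ we get
$$
\int\zeta K'(J-g\kappa)+\int K(aT\zeta-\kappa N\zeta)=0 .
$$
By (\ref{ibp}) and (\ref{fr2}) this becomes
\begin{equation}
\label{en}
\int\zeta K'J=-\int\Bigl(N(\zeta K'g)+K'Nw\,N\zeta+KD^2\zeta(n,n)+2KaT\zeta\Bigr).
\end{equation}
Take first $\zeta=\eta^2$ with a cut-off function $\eta$. By (\ref{gb}) and
Young's inequality,
\begin{equation}
\label{en1}
\int_{B_{5/2}}K'\bigl(J+|Dw|^2\bigr)\le C .
\end{equation}

Now take $0\le\zeta\in\CC_0^\infty(B_{5/2})$ with $\zeta=1$ on $B_2$, and
consider the four terms on the right of (\ref{en}). By (\ref{gb}) and
(\ref{en1}) the first is $O(\delta)$. The second is $O(\delta^{1/2})$, because
$|Nw|\le C\delta+(\ve J)^{1/2}$. The matrix $Kn\otimes n$ is a Lipschitz function
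of $Dv$, and $\int D^2\zeta=0$; so the third term is $O(\delta^{1/4})$ by the
first estimate of the lemma. For the fourth, let $L(w)$ be the primitive of $K$
that vanishes for $s\le1/4$. Then $KaT\zeta=(\tau\cdot DL)(\tau\cdot D\zeta)$,
and $\|DL\|_{\LL^2(B_{5/2})}\le C$ by (\ref{en1}). Since
$|\tau-P^\perp|\le2|Dv-P|$, we may replace $\tau$ by $P^\perp$ at a cost
$O(\delta^{1/4})$. What remains is
$$
\int(P^\perp\cdot DL)(P^\perp\cdot D\zeta)
=-\int\bigl(L(w)-L(0)\bigr)D^2\zeta(P^\perp,P^\perp)=O(\delta^{1/4}).\qedhere
$$
\end{proof}

\begin{lem}
\label{llow}
{\sl We have $s\ge1-C\delta^{1/8}$ in $B_1$.}
\end{lem}

\begin{proof}
By Lemma~\ref{len} and (\ref{gb}), the function $\max\{s,1/3\}-1$ has norm at
most $C\delta^{1/8}$ in $\WW^{1,2}(B_2)$. So there are $r\in(1,2)$ and
$t_0=1-C\delta^{1/8}>3/4$ such that $s>t_0$ on $\partial B_r$. Let $d$ be the
winding number of $Dv$ along this circle.

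Fix a smooth function $\chi$ with $\chi(s)=0$ for $s\le1/3$ and $\chi(s)=1$ for
$s\ge1/2$. For $t\in[1/2,t_0]$ put
$$
k_t=\chi(s)^2(t-s)_+^2,\qquad A_t=\{x\in B_r: s<t\}.
$$
Let $K_t(w)$ be the primitive of $k_t$, as a function of $w$, that vanishes for
$s\le1/3$. For $s\ge t$ it equals a constant $\gamma_t$. Apply the divergence
theorem in $B_r$ to $K_t\,(a\tau-\kappa n)=K_t\,(D\theta)^\perp$, and use
(\ref{ibp}):
\begin{equation}
\label{deg}
\int_{B_r}k_tJ=-\int_{B_r}N(k_tg)-2\pi\gamma_td .
\end{equation}
By (\ref{gb}) we have $|N(k_tg)|\le C\delta(\sqrt{k_t}\,|Dw|+1)$ on $A_t$, and
$N(k_tg)=0$ elsewhere in $B_r$. For $t=t_0$ both integrals in (\ref{deg}) are
$O(\delta^{1/4})$ by Lemma~\ref{len}, while $\gamma_{t_0}\ge c$. Since $d$ is an
integer, $d=0$. Now (\ref{deg}) and Young's inequality give
$$
\int_{B_r}k_t|Dw|^2\le C\delta|A_t|,\qquad 1/2\le t\le t_0 .
$$
The function $z=(t-\max\{s,1/2\})_+^2$ vanishes on $\partial B_r$, and
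$|Dz|^2\le Ck_t|Dw|^2$. For $1/2\le t'<t\le t_0$ the inequality
$\|z\|_{\LL^2}\le C\|Dz\|_{\LL^1}$ yields
$$
(t-t')^2|A_{t'}|\le\int_{B_r} z\le C|A_t|\,\|Dz\|_{\LL^2(B_r)}
\le C\delta^{1/2}|A_t|^{3/2}.
$$
We conclude by Stampacchia's iteration. Put $t_j=t_0-h(1-2^{-j})$ with
$h=C_1\delta^{1/4}$ and a large absolute $C_1$. By induction
$|A_{t_j}|\le16^{-j}|B_2|$. Hence the open set $A_{t_0-h}$ is empty.
\end{proof}

The exponent $3/2$ comes from the next lemma.

\begin{lem}
\label{lcurv}
{\sl We have $\int_{B_{1/2}}|D^2v|^q\le C$.}
\end{lem}

\begin{proof}
We work in $B_1$. By the preceding lemmas, $1/2\le s\le2$ there and
$\int_{B_1}J\le C$. Since $|D^2v|\le C(1+|a|+|\kappa|)$, only $\kappa$ has to be
estimated. Fix $0\le\zeta\in\CC_0^\infty(B_1)$ and put
$$
R=1+|\kappa|+a^2+\ve\kappa^2,\qquad
\E=\int R\,\bigl(\zeta+|D\zeta|+|D^2\zeta|\bigr).
$$
Note that $|D^2F|\le CR$ by (\ref{appF}).

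\medskip
\noindent{\bf Step 1: an equation for $\kappa$.} Applying
$NT-TN=-aN-\kappa T$ to $w$ we get
$$
Na=-\ve T\kappa-(1-\ve)a\kappa+Tg-ag .
$$
Together with (\ref{fr3}) and $Tg=e^{-3w}TF-3ag$, this gives
\begin{align*}
T(e^{-w}a)&=e^{-w}(N\kappa+\kappa^2),\\
N(e^{-w}a)&=-e^{-w}\bigl(\ve T\kappa+(1-2\ve)a\kappa\bigr)-e^{-4w}(5aF-TF).
\end{align*}
The field $T(e^{-w}a)\,n-N(e^{-w}a)\,\tau$ is a rotated gradient. Therefore, with
$\A=n\otimes n+\ve\,\tau\otimes\tau$,
\begin{equation}
\label{keq}
\dv\bigl(e^{-w}\A\,D\kappa+\kappa Z+Y\bigr)=0,
\end{equation}
where
$$
Z=e^{-w}\bigl(\kappa n+(1-2\ve)a\tau\bigr),\qquad Y=e^{-4w}(5aF-TF)\,\tau .
$$
From (\ref{fr1})--(\ref{fr3}) and (\ref{app}) we compute
\begin{align}
\label{d1}
\dv(e^{-w}\A)&=Z-e^{-w}g\,n,\\
\label{d2}
\dv Z&=e^{-w}\bigl(2(1-\ve)(N\kappa+\kappa^2)+\ve\kappa^2-g\kappa-(1-2\ve)a^2\bigr),\\
\label{d3}
\dv Y&=5e^{-w}g\,(N\kappa+\kappa^2)+O(R).
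\end{align}

\noindent{\bf Step 2: the test function.} Let $\psi(t)=\min\{1,|t|^{q-4}\}$.
Define functions $\phi,\Phi,\Psi,M$ of one variable, all vanishing at $0$, by
$$
\phi'=\psi,\qquad \Phi'=\phi,\qquad \Psi=t\phi-\Phi,\qquad M'=t^2\psi .
$$
Then $\Psi'=t\psi$. As $q<2$, the functions $\phi$ and $\Psi$ are bounded, and
$|\Phi|+|M|\le C|t|$. Moreover,
\begin{equation}
\label{asym}
t^4\psi=|t|^q+O(1),\qquad tM=\frac{|t|^q}{q-1}+O(1+|t|).
\end{equation}
Below all these functions are evaluated at $\kappa$. We test (\ref{keq}) with
$\phi\zeta$. By (\ref{d1}),
\begin{align*}
\int e^{-w}\A\,D\kappa\cdot D(\phi\zeta)
&=\int\zeta e^{-w}\psi\,\A(D\kappa,D\kappa)+\int e^{-w}\A(D\Phi,D\zeta)\\
&=\int\zeta e^{-w}\psi\,\A(D\kappa,D\kappa)-\int\Phi\,Z\cdot D\zeta+O(\E),
\end{align*}
whereas
$$
\int\kappa Z\cdot D(\phi\zeta)=\int\zeta Z\cdot D\Psi+\int\kappa\phi\,Z\cdot D\zeta
=-\int\zeta\Psi\dv Z+\int\Phi\,Z\cdot D\zeta .
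$$
The terms with $\Phi Z$ cancel. Using (\ref{d2}), (\ref{d3}) and
$\A(D\kappa,D\kappa)\ge(N\kappa)^2$ we arrive at
\begin{equation}
\label{k1}
\int\zeta e^{-w}\psi\,(N\kappa)^2\le
\int\zeta e^{-w}\bigl(2(1-\ve)\Psi+5g\phi\bigr)(N\kappa+\kappa^2)+C\E .
\end{equation}

\noindent{\bf Step 3: integration along the gradient lines.} Let $\mu$ be either
$e^{-w}$ or $e^{-w}g$. Then $|\mu|\le C$ and $|N\mu|\le C(1+\ve|\kappa|)$. So for
any $\CC^1$--function $H=H(\kappa)$ with $|H|\le C|\kappa|$, formula (\ref{ibp})
gives
\begin{equation}
\label{k2}
\int\zeta\mu\,(NH+\kappa H)=-\int H\,N(\zeta\mu)=O(\E).
\end{equation}
Put
$$
X=\int\zeta e^{-w}\psi\,\kappa^2N\kappa,\qquad I=\int\zeta e^{-w}|\kappa|^q .
$$
We have the pointwise identities
\begin{align*}
\phi\,(N\kappa+\kappa^2)&=(N\Phi+\kappa\Phi)+\kappa\Psi,\\
\Psi\,(N\kappa+\kappa^2)&=\bigl(N(\kappa\Psi)+\kappa\cdot\kappa\Psi\bigr)-\psi\,\kappa^2N\kappa .
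\end{align*}
Hence (\ref{k2}), with $H=\Phi$ and with $H=\kappa\Psi$, turns (\ref{k1}) into
$$
\int\zeta e^{-w}\psi\,(N\kappa)^2\le-2(1-\ve)X+C\E .
$$
On the other hand, (\ref{k2}) with $H=M$ and (\ref{asym}) give
$X=-I/(q-1)+O(\E)$. Consequently
$$
0\le\int\zeta e^{-w}\psi\,(N\kappa+2\kappa^2)^2\le2(1+\ve)X+4I+C\E
\le\Bigl(4-\frac2{q-1}\Bigr)I+C\E .
$$
Since $q<3/2$, it follows that $I\le C\E$.

Finally take $\zeta=\eta^k$, where $\eta$ is a cut-off function equal to $1$ on
$B_{1/2}$ and $k\ge2q/(q-1)$ is an integer. Then
$\E\le C+C\int|\kappa|\eta^{k-2}\le C+CI^{1/q}$ by H\"older's inequality. So
$I\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
Take $v_k$ from Lemma~\ref{lapp}. For large $k$ we have
$|v_k-P\cdot x|\le2\delta$, so (i) follows from Lemma~\ref{lup}.

Let $|P|=1$. By Lemma~\ref{lcurv} the $v_k$ are bounded in $\WW^{2,q}(B_{1/2})$.
This gives (iii), and we may assume that $Dv_k\to Du$ almost everywhere in
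$B_{1/2}$. Then (ii) follows from Lemmas~\ref{lup} and~\ref{llow}. Further,
$\kappa_k\to\kappa$ weakly in $\LL^q$, and by Lemma~\ref{len} $a_k\to a$ and
$Dw_k\to Dw$ weakly in $\LL^2$. Passing to the limit in (\ref{app}) we get (iv).

For (v) we test (\ref{fr3}), written for $v_k$, with $G(p_k(x),x)$:
$$
\int\Bigl(3p_kG_p\,(a_k^2+\ve_k\kappa_k^2)+a_k\,\tau_k\cdot G_x
-\kappa_k(3F_kG_p+n_k\cdot G_x)\Bigr)=0 .
$$
The coefficients are bounded and converge almost everywhere. We drop the
nonnegative term with $\ve_k$ and use the weak lower semicontinuity of the
$\LL^2$--norm.
\end{proof}

\section{On the modulus of the gradient near the critical set}

In this section and the next we use the normalization
\begin{equation}
\label{norm}
\begin{gathered}
u\mbox{ is a solution in }B_3,\qquad |Du|\le1,\\
f\mbox{ has compact support in }\R^2,\qquad \|f\|_{\CC^{1,1}(\R^2)}\le1 .
\end{gathered}
\end{equation}
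To have the modulus of the gradient defined at every point, we put
$$
s(x)=\lim_{r\to0}\|Du\|_{\LL^\infty(B(x,r))},\qquad U=\{x\in B_3:s(x)>0\}.
$$
The function $s$ is upper semicontinuous.

\begin{ttt}
\label{speed}
{\sl Assume (\ref{norm}). Then $s$ is continuous and equals $|Du|$ almost
everywhere. Moreover $u\in\WW^{2,q}_\loc(U)$, $s\in\WW^{1,2}_\loc(U)$,
$Ns=f/s^2$ in $U$, and
$$
\int_{U\cap B_2}|Ds|^q\le C .
$$}
\end{ttt}

We begin with the discs to which Theorem~\ref{flat} can be applied.

\begin{df}
\label{dreg}
Put $S(x,r)=r|f(x)|+r^2|Df(x)|+r^3$. A disc $B(x,r)\subset B_3$ is {\it regular}
if
$$
S(x,r)\le s(x)^3\qquad\mbox{and}\qquad s\le2s(x)\ \mbox{ in }B(x,r).
$$
\end{df}

\begin{lem}
\label{lreg}
{\sl For each $\sigma\in(0,1/10]$ there are $c\in(0,1)$ and $C$, depending only
on $\sigma$ and $q$, such that for every regular disc $B(x,r)$ we have
$\bigl||Du|-s(x)\bigr|\le\sigma s(x)$ almost everywhere in $B(x,cr)$, and
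\begin{equation}
\label{loc}
\int_{B(x,cr)}|D^2u|^q\le Cs(x)^qr^{2-q}.
\end{equation}
Assertions (iv) and (v) of Theorem~\ref{flat} hold in $B(x,cr)$.}
\end{lem}

\begin{proof}
By (\ref{scal}) with $\lambda=s(x)$ we may assume that the disc is $B_1$, that
$u(0)=0$, $s(0)=1$, $s\le2$ and $\|f\|_{\CC^{1,1}(B_1)}\le3$. Put
$u_t(z)=u(tz)/t$.

We claim that for each $\delta\in(0,1)$ there is $c(\delta)>0$ such that
\begin{equation}
\label{fl}
|u_t(z)-P\cdot z|\le\delta\ \mbox{ in }B_5
\end{equation}
for some $t\in[c(\delta),\delta/5]$ and some $|P|\le2$. Otherwise there are
solutions $u^j$ for which (\ref{fl}) fails for all $t\in[1/j,\delta/5]$. A
subsequence of the rescaled functions $(u^j)_{1/\sqrt j}$ converges locally
uniformly to a $2$--Lipschitz solution of $\Delta_\infty u=0$ in $\R^2$. By
Savin's theorem \cite{Sa} such a solution is $\CC^1$, so it satisfies (\ref{fl})
with $\delta/2$ at some scale $t'$. Then $u^j$ satisfies (\ref{fl}) at the scale
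$t'/\sqrt j$ for large $j$, a contradiction.

The right-hand side for $u_t$ has norm at most $\delta$ in $\CC^{1,1}(B_5)$.
Since $s(0)=1$, Theorem~\ref{flat}(i) applied to $u_t/2$ shows that $|P|\ge9/10$
if $\delta$ is small. So the whole of Theorem~\ref{flat} applies to $u_t/|P|$,
with $2\delta$ in place of $\delta$. In particular
$\bigl||Du|-|P|\bigr|\le C\delta^{1/8}$ in $B_{t/2}$, and hence also
$\bigl|1-|P|\bigr|\le C\delta^{1/8}$. It remains to choose $\delta$ in terms of
$\sigma$.
\end{proof}

By upper semicontinuity, each point of $U$ is the centre of a regular disc. So
Lemma~\ref{lreg} shows that $s$ is continuous at the points of $U$; at its zeros
it is continuous anyway. All assertions of Theorem~\ref{speed} except the
integral bound follow as well. Using a partition of unity we also see that
(\ref{jac}) holds for every $\CC^1$--function $G$ with $G_p\ge0$ that vanishes
for small $p$ and for $x$ outside a compact subset of $B_3$.

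To choose $G$ we need two facts about $f$. The first is a special case of the
results of \cite{GG}; we include the short proof.

\begin{lem}
\label{lgl}
{\sl For $\lambda>0$ we have
$\bigl|\{x\in B_3:|Df|^2>\lambda|f|\}\bigr|\le C/\lambda$.}
\end{lem}

\begin{proof}
By Fubini's theorem it suffices to consider a function $\varphi$ of one variable
with $|\varphi'|,|\varphi''|\le1$ and the set
$E=\{t\in(-3,3):\varphi'^2>\lambda|\varphi|\}$. For $t\in E$ let
$b=|\varphi'(t)|$ and $I_t=(t-b/2,t+b/2)$. On $I_t$ we have
$b/2\le|\varphi'|\le3b/2$, and on $E\cap I_t$ we have
$|\varphi|\le9b^2/(4\lambda)$. Hence $|E\cap I_t|\le9|I_t|/\lambda$. Any compact
subset of $E$ is covered by finitely many intervals $I_t\subset(-4,4)$ with
multiplicity at most two.
\end{proof}

\begin{lem}
\label{lpi}
{\sl There are functions $0\le\Pi\in\CC^{1,1}(\R^2)$ and
$0\le\Lambda\in\LL^1(B_3)$ with
$\|\Pi\|_{\CC^{1,1}}+\|\Lambda\|_{\LL^1(B_3)}\le C$ such that
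\begin{equation}
\label{pi1}
\Pi\le|f|^{3/2},\qquad |D\Pi|\le C|f|,
\end{equation}
and, almost everywhere in $B_3$,
\begin{equation}
\label{pi2}
f^2\le\Lambda\,\Pi^{4/3},\qquad |Df|+|D^2\Pi|\le C\Lambda\,\Pi^{1/3}.
\end{equation}}
\end{lem}

\begin{proof}
Let $d(x)=\dist(x,\{f=0\})$. On $\{f\ne0\}$ let $\tilde d$ be the regularized
distance \cite[Chapter~VI, Theorem~2]{St}. It is smooth, comparable to $d$, and
satisfies $|D\tilde d|\le C$, $|D^2\tilde d|\le C/d$. On this set put
$$
\rho=\bigl(\tilde d^{\,-2}+|f|^{-1}\bigr)^{-1/2},\qquad \Pi=|f|\rho,\qquad
\Lambda=\bigl(|f|/\rho^2\bigr)^{2/3},
$$
and put $\Pi=\Lambda=0$ on $\{f=0\}$.

The number $r=\min\{d(x),|f(x)|^{1/2}\}$ is comparable to $\rho(x)$. Since $f$
keeps its sign in $B(x,r)$, Taylor's formula gives $r|Df(x)|\le|f(x)|+r^2/2$.
Thus $|Df|\le C|f|/\rho$. We see that both $\varphi=|f|$ and $\varphi=\tilde d$
satisfy
$$
|D\varphi|\le C\varphi/\rho,\qquad |D^2\varphi|\le C\varphi/\rho^2 .
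$$
For positive functions these inequalities are preserved by sums, products and
powers. So $|D\Pi|\le C|f|$ and $|D^2\Pi|\le C|f|/\rho$ on $\{f\ne0\}$. Since
$|f|\le d$, we get $\Pi\le Cd^2$, $|D\Pi|\le Cd$ and $|D^2\Pi|\le C$. Hence
$\Pi\in\CC^{1,1}(\R^2)$. Now (\ref{pi1}) is clear, and (\ref{pi2}) follows from
the identities $f^2=\Lambda\Pi^{4/3}$, $|f|/\rho=\Lambda\Pi^{1/3}$ and the fact
that $Df$ and $D^2\Pi$ vanish almost everywhere on $\{f=0\}$.

Finally, $|f|\le d|Df|+d^2/2$, so either $|f|\le d^2$ or $|f|\le2d|Df|$. In both
cases
$$
|f|/\rho^2=1+|f|/\tilde d^{\,2}\le C\bigl(1+|Df|^2/|f|\bigr).
$$
As $2/3<1$, Lemma~\ref{lgl} shows that $\int_{B_3}\Lambda\le C$.
\end{proof}

\begin{lem}
\label{lw}
{\sl Let $\beta=2(2-q)/3\in(1/3,2/3)$. Then
$$
\int_{U\cap B_2}\Bigl(\frac p{p+\Pi}\Bigr)^{\beta}|Ds|^2\le C .
$$}
\end{lem}

\begin{proof}
Put $\gamma=\beta-1/3>0$. Let $h$ be a smooth function on $[0,\infty)$ that
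vanishes near $0$ and satisfies $0\le h''\le\gamma(1+\gamma)p^{\gamma-1}$. Then
$0\le h\le ph'$ and $h'\le2p^\gamma$. Let $\eta\in\CC_0^\infty(B_3)$ be a cut-off
function equal to $1$ on $B_2$, and put
$$
A=p+\Pi(x),\qquad \Gamma=h(p)A^{-\beta},\qquad G=\eta^2\Gamma .
$$
Since $\beta<2/3$, we have
\begin{equation}
\label{G1}
\tfrac13h'A^{-\beta}\le\Gamma_p\le2A^{-1/3},\qquad \Gamma\le3p\Gamma_p,\qquad
\Gamma_{pp}\ge h''A^{-\beta}-CA^{-4/3}.
\end{equation}
By (\ref{pi1}),
\begin{equation}
\label{G2}
\begin{gathered}
|\Gamma_x|\le C\Gamma|f|/A,\qquad |\Gamma_{px}|\le C|f|A^{-4/3},\\
|\Gamma_{xx}|\le C\bigl(f^2A^{-4/3}+|D^2\Pi|A^{-1/3}\bigr).
\end{gathered}
\end{equation}

Thus $G$ is admissible in (\ref{jac}). The function $3fG_p+n\cdot G_x$, evaluated
at $(p(x),x)$, is bounded, belongs to $\WW^{1,q}$ and has compact support in $U$.
So we may apply (\ref{ibp}) to it. Using $Np=3f$ and $Nn=a\tau$ we obtain
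$$
\int\bigl(3pG_pa^2+9f^2G_{pp}\bigr)\le
-\int\Bigl(2a\,\tau\cdot G_x+3G_pNf+6f\,n\cdot G_{px}+G_{xx}(n,n)\Bigr).
$$
Here $A\le C$ and $\Gamma\le CA^{2/3}$. As $A\ge\Pi$, (\ref{pi2}) gives
$$
f^2A^{-4/3}+\bigl(|f|+|Df|+|D^2\Pi|\bigr)A^{-1/3}\le C(1+\Lambda).
$$
By (\ref{G1}) and (\ref{G2}), the last three terms on the right are therefore
bounded by $C(1+\Lambda)$, and so is the negative part of $9f^2G_{pp}$. For the
first term on the right, Young's inequality and $\Gamma\le3p\Gamma_p$ give
$$
2|a||G_x|\le pG_pa^2+C\Gamma\bigl(f^2A^{-2}+|D\eta|^2\bigr)
\le pG_pa^2+C(1+\Lambda).
$$
Consequently
$$
\int_{U\cap B_2}A^{-\beta}\bigl(ph'a^2+f^2h''\bigr)\le C .
$$
Now let $h''$ increase to $\gamma(1+\gamma)p^{\gamma-1}$. By monotone convergence
the integral of $A^{-\beta}p^{1+\gamma}(a^2+f^2/p^2)$ is at most $C$. This is the
assertion, since $p^{1+\gamma}=s^2p^\beta$ and $|Ds|^2=s^2(a^2+f^2/p^2)$.
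\end{proof}

\begin{proof}[Proof of Theorem~\ref{speed}]
Only the integral bound remains. Where $p\ge\Pi$, the weight in Lemma~\ref{lw} is
at least $1/2$, and $|Ds|^q\le1+|Ds|^2$. Where $0<p<\Pi$, (\ref{pi1}) gives
$$
|Ds|\ge|Ns|=|f|\,p^{-2/3}\ge(\Pi/p)^{2/3}.
$$
Hence there $|Ds|^q\le(p/\Pi)^\beta|Ds|^2\le2\bigl(p/(p+\Pi)\bigr)^\beta|Ds|^2$.
Now apply Lemma~\ref{lw}.
\end{proof}

\section{The estimate for the Hessian}

We can now prove the main result of the paper.

\begin{ttt}
\label{main}
{\sl Let $\Omega\subset\R^2$ be open, $f\in\CC^{1,1}_\loc(\Omega)$, and let $u$ be
a viscosity solution of $\Delta_\infty u=f$ in $\Omega$. Then
$u\in\WW^{2,q}_\loc(\Omega)$ for every $q\in(1,3/2)$. If $\Omega=B_2$, the
estimate~(\ref{est}) holds.}
\end{ttt}

Assume (\ref{norm}) for the moment. Fix the constant $c$ of Lemma~\ref{lreg} that
corresponds to $\sigma=1/10$, and extend $Ds$ by zero outside $U$. For
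$x\in U\cap B_1$ let $r(x)$ be the largest $r\le1/2$ such that $B(x,r)$ is
regular.

\begin{lem}
\label{lstop}
{\sl For $x\in U\cap B_1$ and $r=r(x)$ we have
$$
\frac{s(x)}r\le C+\frac C{r^2}\int_{B(x,2r)}|Ds| .
$$}
\end{lem}

\begin{proof}
If $r=1/2$, this is clear. Otherwise, by continuity, either $S(x,r)=s(x)^3$ or
the maximum of $s$ on $\overline B(x,r)$ equals $2s(x)$.

Suppose that $S(x,r)=s(x)^3$. By Taylor's formula and the equivalence of norms on
the space of affine functions,
$$
|f(x)|+r|Df(x)|\le\frac C{r^2}\int_{B(x,cr)}|f|+Cr^2 .
$$
In $B(x,cr)\subset U$ we have $|f|=s^2|Ns|\le4s(x)^2|Ds|$. Hence
$$
s(x)^3\le\frac{Cs(x)^2}r\int_{B(x,cr)}|Ds|+Cr^3 .
$$
Divide by $rs(x)^2$ and note that $r\le s(x)$.

Suppose now that $s$ attains the value $2s(x)$ on $\overline B(x,r)$. Put
$\ell(z)=\min\{r,2r-|z-x|\}$. Let $y$ maximize $\ell s$ on $\overline B(x,2r)$,
and write $\ell=\ell(y)$. Then
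$$
\ell\,s(y)\ge2r\,s(x),\qquad s(y)\ge2s(x).
$$
In $B(y,\ell/2)$ we have $\ell(\cdot)\ge\ell/2$, and so $s\le2s(y)$. Taylor's
formula gives $S(y,\ell/2)\le2S(x,r)\le s(y)^3$. Thus $B(y,\ell/2)$ is regular.
The function $z=(s-\frac{11}{10}s(x))_+$ belongs to $\WW^{1,2}(B(x,2r))$. By
Lemma~\ref{lreg} it vanishes on $B(x,cr)$ and is at least $s(y)/3$ on
$B(y,c\ell/2)$. The Sobolev--Poincar\'e inequality gives
$$
r\,s(x)\le\ell\,s(y)\le C\|z\|_{\LL^2(B(x,2r))}\le C\int_{B(x,2r)}|Ds| .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to prove (\ref{est}). By Theorem~\ref{flat}(i) with $P=0$ and
(\ref{scal}), the function $u$ is Lipschitz in $B_{3/2}$, with a constant bounded
by the right-hand side of (\ref{est}). Cover $B_1$ by finitely many discs of
radius $1/8$ with centres in $B_1$. Rescale each of them to $B_1$ by
(\ref{scal}), and multiply $f$ by a cut-off function equal to $1$ on $B_3$. In
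this way the problem is reduced to showing that (\ref{norm}) implies
$\|D^2u\|_{\LL^q(B_1)}\le C$.

By Vitali's covering lemma there are points $x_j\in U\cap B_1$ such that, with
$r_j=r(x_j)$, the discs $B(x_j,cr_j)$ cover $U\cap B_1$ and the discs
$V_j=B(x_j,cr_j/5)$ are disjoint. Let $\mathcal M$ be the Hardy--Littlewood
maximal function of $|Ds|1_{B_2}$. By Lemma~\ref{lstop},
$s(x_j)/r_j\le C(1+\mathcal M)$ everywhere in $V_j$. Using (\ref{loc}), the
maximal theorem and Theorem~\ref{speed} we get
$$
\int_{U\cap B_1}|D^2u|^q\le C\sum_j\Bigl(\frac{s(x_j)}{r_j}\Bigr)^qr_j^2
\le C\sum_j\int_{V_j}(1+\mathcal M)^q\le C+C\int_{U\cap B_2}|Ds|^q\le C .
$$

It remains to see that $D^2u$ has no part on the critical set. For $t>0$ the map
$\Theta_t(\xi)=(1-t/|\xi|)_+\,\xi$ is $1$--Lipschitz. Since $s$ is continuous,
$\Theta_t(Du)$ vanishes almost everywhere in a neighbourhood of each zero of $s$.
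Near the points of $U$ it is of class $\WW^{1,q}$. Hence
$\Theta_t(Du)\in\WW^{1,q}(B_1)$, and its derivative is bounded by $|D^2u|1_U$. As
$t\to0$ these maps converge to $Du$ in $\LL^\infty$, and the theorem follows.
\end{proof}

Neither the range of $q$ nor the assumption on $f$ can be improved in these
scales.

\begin{ttt}
\label{sharp}
{\sl (i) There is a solution of (\ref{eq}) in $\R^2$ with constant $f$ that is not
in $\WW^{2,3/2}_\loc$.

(ii) There are $f\in\bigcap_{\alpha<1}\CC^{1,\alpha}(\R^2)$ and a solution
$u\in\CC^1(\R^2)$ of (\ref{eq}) without critical points such that
$Du\notin\BV_\loc$.}
\end{ttt}

\begin{proof}
(i) Take $u=|x_1|^{4/3}$ and $f=64/81$. The equation holds classically for
$x_1\ne0$. At a point with $x_1=0$ no test function touches $u$ from above, and
one that touches from below has zero gradient. Finally,
$|x_1|^{-2/3}\notin\LL^{3/2}_\loc$.

(ii) Let $0\ne\omega\in\CC_0^\infty(0,1)$. For $j\ge2$ put
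$\ell_j=1/(j\log^2j)$ and $t_j=\sum_{i\ge j}\ell_i$. Define $V$ by $V(0)=0$ and
$$
V'(t)=\sum_{j\ge2}\frac1j\,\omega\Bigl(\frac{t-t_{j+1}}{\ell_j}\Bigr).
$$
The terms have disjoint supports. Let $u=x_1+V(x_2)$, and let
$f=(V'^2V'')(x_2)$ for $x_2\ne0$, $f=0$ for $x_2=0$. The $j$-th term contributes
to $f$ a bump whose $\CC^{1,\alpha}$--norm is at most $Cj^{-3}\ell_j^{-2-\alpha}$.
These numbers tend to zero, so $f\in\CC^{1,\alpha}$ for all $\alpha<1$. The
equation holds classically for $x_2\ne0$. Since $t_j$ is comparable to
$1/\log j$, we have $V(t)=o(t^2)$ as $t\to0$, and so it holds in the viscosity
sense on the line $x_2=0$. As $\sum1/j=\infty$, the function $V'$ has infinite
variation near $0$.
\end{proof}

\section{Application to the level sets of solutions}

H\"older continuity of the gradient does not by itself imply the Morse--Sard
property in the plane. Integrability of the Hessian does. We use the following
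result.

\begin{ttt}[\cite{BKK}]
\label{bkk}
{\sl Let $B\subset\R^2$ be a disc and let $v\in\WW^{2,1}(B)$ be continuous. Then
$v$ maps the set of points where it is differentiable with zero differential onto
a null set. For almost every $y\in\R$ the set $v^{-1}(y)$ consists of finitely
many disjoint $\CC^1$--curves with absolutely continuous tangents. Each of them
is either closed or an arc that meets $\partial B$ transversally at its
endpoints.}
\end{ttt}

\begin{cor}
\label{levels}
{\sl Let $u$ be a solution of (\ref{eq}) with $f\in\CC^{1,1}_\loc(\Omega)$. Then

(i) at almost every point $u$ has a Taylor expansion of second order, and its
coefficients satisfy (\ref{eq});

(ii) the critical values of $u$ form a set of Lebesgue measure zero;

(iii) if the closure of a disc $B$ lies in $\Omega$, then for almost every $y$
the set $B\cap u^{-1}(y)$ is a finite disjoint union of $\CC^1$--curves with
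absolutely continuous tangents. In particular its total curvature is finite.}
\end{cor}

\begin{proof}
A continuous function of class $\WW^{2,q}_\loc$ on an open subset of $\R^2$, with
$q>1$, has a Taylor expansion of second order almost everywhere \cite{CZ}. At
such a point we may use the Taylor polynomial plus or minus $t|x-x_0|^2$ as a
test function and let $t\to0$. So (i) follows from Theorem~\ref{main}. Assertions
(ii) and (iii) follow from Theorems~\ref{main} and~\ref{bkk}.
\end{proof}

\end{document}
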